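\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{lem}{LEMMA}[section]
\newtheorem{theo}[lem]{THEOREM}
\newtheorem{hyp}[lem]{Hypothesis}
\newtheorem*{main}{MAIN THEOREM}
\newtheorem*{lemA}{LEMMA A.1}
\newtheorem*{lemB}{LEMMA B.1}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\cC{{\mathcal C}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\title{\bf Schwarzian Derivatives and the 1:4 Resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all configurations of limit cycles in Arnold's model
$\dot z=\varepsilon z+Az|z|^2+\bar z^3$ for the 1:4 resonance, by following the
sign of a Schwarzian derivative around each closed orbit. At most two limit
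cycles surround the origin, and the total number is $0$, $1$, $2$ or $5$.
\end{abstract}

\section{Introduction.}

In 1977 V.~I.~Arnold proposed the equation
\begin{equation}\label{model}
\dot z~=~\varepsilon z+Az|z|^2+\bar z^{\,3}\,,\qquad z,\ \varepsilon,\ A\in\C\,,
\end{equation}
as the model for a periodic orbit which loses stability with multipliers
near $\pm i$. (See \cite{A1}, \cite[\S35]{A2}.) It is the one strong resonance
whose model has resisted a complete analysis \cite{CLW}. The conjectural
bifurcation diagrams, computed by Berezovskaya and Khibnik \cite{BK} and by
Krauskopf \cite{K}, never show more than two limit cycles around the origin. To our
knowledge this bound has not been proved. We will prove it in the following
sharper form.

\begin{main}
For every $\varepsilon$ and $A$, the limit cycles of $(\ref{model})$ form one of
the following configurations, and each configuration occurs.
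\begin{itemize}
\item[{\bf(a)}] There is no limit cycle.
\item[{\bf(b)}] There is a single hyperbolic cycle, which surrounds the origin.
\item[{\bf(c)}] There are two hyperbolic cycles, or one cycle of multiplicity two,
surrounding nine equilibria.
\item[{\bf(d)}] There are five hyperbolic cycles. One surrounds nine equilibria.
The other four have the opposite stability, and each surrounds one nonzero
equilibrium.
\end{itemize}
Cases {\bf(c)} and {\bf(d)} require $0<|\re A|<1<|\im A|$. For each $A$, a
non-hyperbolic limit cycle occurs along at most one ray in the $\varepsilon$-plane.
\end{main}

Several parts of this picture were known. Wan \cite{W} studied the Hopf
bifurcations. Neishtadt \cite{N} treated the nearly Hamiltonian case, where he
found two cycles around the origin. For $|\im A|\le1$ at most one cycle surrounds
the origin. (See \cite{CS} and the account in \cite{AGP}.) Zegeling \cite{Z} showed
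that the cycles which do not surround the origin number zero or four. The closest
earlier work is that of \'Alvarez, Gasull and Prohens \cite{AGP}, who used Abel
equations to prove uniqueness in parts of the remaining range $|\im A|>1$.
A finite bound for the polynomial vector fields of each degree has recently been
announced \cite{O}; our concern is the exact count. None of these results is used
below. We do not address the other part of Arnold's problem, which is to
justify the computed partition of the $A$-plane by the order of the saddle
connections.

The method has a parallel in an idea of Bonifant and Milnor \cite{BM}. On a cylinder with
two invariant boundary circles, a Schwarzian derivative of constant sign makes
the cross-ratio of two orbits with the boundaries monotone, and this is
incompatible with recurrence. Section~\ref{pre} puts (\ref{model}) into that form.
Our Schwarzian does change sign. However, once its values at equal heights of a
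closed orbit are added together, the sign changes are governed by the position of
one point relative to a nested family of chords of a circle.

Section~\ref{one} treats the case of {\it no change of sign\/}, and
Section~\ref{fold} shows that {\it one change of sign\/} allows only two cycles.
Here we borrow from Yu, Huang and Liu \cite{YHL}, who solved a problem of
\cite{G} on trigonometric Abel equations by showing that all multiple cycles are
double and of the same type. (See also \cite{HTZ}.) Section~\ref{small} deals with
{\it two changes of sign\/}, and \S\ref{co} decides which cycles can coexist. Two
elementary lemmas are proved in the appendices.

\section{Preliminaries.}\label{pre}

Write $A=a+ib$ and $z=\sqrt\rho\,e^{i\varphi/4}$, and set
$$p(\varphi)=a+\cos\varphi\,,\qquad q(\varphi)=b-\sin\varphi\,.$$
After multiplying time by $4$, equation (\ref{model}) induces the system
$$\dot\rho=\tfrac12\rho\,(\re\varepsilon+\rho p)\,,\qquad
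\dot\varphi=\im\varepsilon+\rho q$$
on the cylinder $\cC=(\R/2\pi\Z)\times(0,\infty)$, which is the quotient of
$\C\smallsetminus\{0\}$ by a quarter turn. A closed orbit in $\cC$ is a simple closed
curve. If it is {\it essential\/}, it lifts to one closed orbit around the origin.
If it is {\it contractible\/}, it lifts to four closed orbits which do not surround
the origin. Lifting preserves stability and multiplicity.

The divergence of (\ref{model}) is $2\re\varepsilon+4a|z|^2$. If it vanishes
identically, the flow is Hamiltonian and has no limit cycle. Otherwise, by
Bendixson's criterion, closed orbits require
\begin{equation}\label{bend}
a\,\re\varepsilon~<~0\,.
\end{equation}
Suppose that (\ref{bend}) holds and $\im\varepsilon=0$. Then $\varphi$ is monotone on
every orbit, so a closed orbit is essential and forces $|b|>1$. The function
$w=1/\rho$ satisfies the linear equation $dw/d\varphi=-(w\re\varepsilon+p)/(2q)$,
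whose return map is affine with slope different from $1$. Thus we are in case
{\bf(a)} or {\bf(b)}.

Complex conjugation replaces $(\varepsilon,A)$ by $(\bar\varepsilon,\bar A)$. Reversing
time and rotating by $\pi/4$ replaces it by $(-\varepsilon,-A)$. Rescaling $z$ and $t$
multiplies $\varepsilon$ by any positive number. So we may assume the following from
now on.

\begin{hyp}\label{H}
We have $a>0$ and $\varepsilon=-aR-i$ with $R>0$, so that
\begin{equation}\label{sys}
\dot\rho=\tfrac12\rho\,(\rho p-aR)\,,\qquad\dot\varphi=y\,,\qquad{\rm where}\qquad
y=\rho q-1\,.
\end{equation}
\end{hyp}

We call $y$ the {\it height\/}. Introduce a new time $s$ by $ds=\frac12\rho\,dt$.
Differentiating $y$, and using $\rho q=1+y$, gives
\begin{equation}\label{ydot}
\frac{dy}{ds}=B+yM\,,\qquad{\rm where}\qquad B=p-aRq\,,\quad M=a-\cos\varphi\,.
\end{equation}
Both $M$ and $B$ are restrictions to the unit circle
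$P(\varphi)=(\cos\varphi,\sin\varphi)$ of affine functions on the plane. The affine map
$(M,B)$ has determinant $-aR$, and vanishes at the single point
$$O=(a,\,Y_0)\,,\qquad Y_0=b-2/R\,.$$
We call $O$ the {\it pivot\/}, and write $\D$ for the open unit disk. The equilibria of
(\ref{sys}) are the points with $y=0$ and $B=0$.

\begin{lemA}
Let $\Gamma$ be a closed orbit of $(\ref{sys})$. Then $\varphi$ and $y$ are
non-constant on $\Gamma$, and the following hold.
\begin{itemize}
\item[{\bf1.}] If $\Gamma$ is essential, then $y\ne0$ on $\Gamma$, so that $\Gamma$ is a graph
$\rho=\rho(\varphi)$.
\item[{\bf2.}] If $\Gamma$ is contractible, then $\varphi$ ranges over an interval
$[\varphi_-,\varphi_+]$ of length less than $2\pi$ on which $q>0$. The orbit runs from
$\varphi_-$ to $\varphi_+$ with $y>0$, and returns with $y<0$.
\item[{\bf3.}] If $q>0$ on $\Gamma$, then $\Gamma$ consists of one arc on which $y$ is strictly
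increasing and one on which it is strictly decreasing.
\end{itemize}
\end{lemA}

For the proof, see Appendix A. An essential closed orbit will be called
{\it outer\/} if $y>0$ on it, and {\it inner\/} if $y<0$. An outer orbit forces $q>0$
everywhere, that is $b>1$.

\medskip
The Schwarzian derivative enters as follows. Where $q$ and $y$ are nonzero, the
Cherkas coordinate $r=-1/y$ (compare \cite{C}) turns the equation of the orbits into
$$\frac{dr}{d\varphi}~=~r(1-r)\,\frac{Br-M}{2q}\,.$$
The invariant circles $r=1$ and $r=0$ represent the origin and infinity. The
Schwarzian of the map $r_0\mapsto r$ from one fiber to a later one is the integral of
the third $r$-derivative of the right side, namely $-3B/q$, against the positive
weight $(\partial r/\partial r_0)^2\,d\varphi$. Correspondingly, the cross-ratio of two
solutions with the invariant circles, which is just $\rho_1/\rho_2$, satisfies
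\begin{equation}\label{cross}
\frac{d}{d\varphi}\log\frac{r_2(1-r_1)}{r_1(1-r_2)}~=~(r_2-r_1)\,\frac{B}{2q}\,.
\end{equation}
If $B/q$ has constant sign, the argument of \cite{BM} applies at once. But $B$ changes
sign whenever there are nine equilibria.

We therefore collect the contributions which come from equal heights. For a closed
orbit $\Gamma$, define a signed measure $\nu$ on the range of $y$ by
$$\int G(\eta)\,d\nu(\eta)~=~\oint_\Gamma G(y)\,M\,ds\,.$$
It has no atoms, since $y$ is analytic and non-constant. Since $\oint G(y)\,dy=0$,
equation (\ref{ydot}) gives
\begin{equation}\label{push}
-\oint_\Gamma G(y)\,B\,ds~=~\int G(\eta)\,\eta\,d\nu(\eta)\,.
\end{equation}
Thus $\eta\,d\nu$ is the push-forward of $-B\,ds$, and we call $\nu$ the
{\it folded Schwarzian\/} of $\Gamma$.

\begin{lem}\label{mom}
The multiplier of $\Gamma$ is $e^\Lambda$, where $\Lambda=\int d\nu$. If $\Gamma$ is
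outer, then
\begin{equation}\label{m-out}
\int\frac{\eta}{1+\eta}\,d\nu~>~0\,.
\end{equation}
If $\Gamma$ is contractible, then
\begin{equation}\label{m-con}
\int\frac{\eta}{1+\eta}\,d\nu~=~\int\frac{\eta^2}{1+\eta}\,d\nu~=~0\,.
\end{equation}
\end{lem}

{\bf Proof.} In the coordinates $(\varphi,\log\rho)$ the divergence of (\ref{sys}) is
$\frac12\rho p-\rho\cos\varphi=\frac12\rho M$. Its integral over a period is
$\oint M\,ds$, which proves the first statement. In the other two cases $q>0$ on
$\Gamma$, hence $1+y>0$, and
\begin{equation}\label{dphi}
\frac{d\varphi}{2q}~=~\frac{y\,ds}{1+y}\,.
\end{equation}
Together with (\ref{push}), this shows that the two integrals in (\ref{m-con}) equal
$\oint M\,d\varphi/(2q)$ and $-\oint B\,d\varphi/(2q)$. Both vanish if $\Gamma$ is
contractible. If $\Gamma$ is outer, the first equals
$\frac a2\int_0^{2\pi}d\varphi/q>0$, since $-\cos\varphi=q'$.\qed

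\section{No Change of Sign.}\label{one}

\begin{theo}\label{t-one}
If $O\notin\D$, then $(\ref{sys})$ has at most one closed orbit. Such an orbit is
essential, hyperbolic and repelling.
\end{theo}

We need two lemmas. The first is a version of the criterion of \cite{AGG}.

\begin{lem}\label{l-sign}
Suppose that $\lambda=c_1M+c_2B$ is non-negative on the unit circle, where
$(c_1,c_2)\ne(0,0)$. Then $n=c_1-c_2y$ has no zero on a closed orbit, and the folded
Schwarzian of the orbit is a nonzero measure with the sign of $n$.
\end{lem}

{\bf Proof.} By (\ref{ydot}) we have $dn/ds=Mn-\lambda$. Along the orbit, $\lambda$ has
only isolated zeros, so $n\exp(-\int M\,ds)$ is strictly decreasing. Hence $n$
vanishes at most once on the whole time axis. Being periodic, it never vanishes. Now
$M\,ds=(\lambda/n)\,ds+dn/n$, and $G(y)\,dn/n$ is exact. Therefore
$\int G\,d\nu=\oint G(y)(\lambda/n)\,ds$.\qed

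\begin{lem}\label{l-dir}
If there is an outer orbit, then $R(b+1)>1$. If there is an inner orbit, then
$R(b+1)<1$ and $Y_0<-1$. In particular, the two kinds never coexist.
\end{lem}

{\bf Proof.} Along an essential orbit $\rho(\varphi)$, equations (\ref{sys}) give
\begin{equation}\label{ham}
\frac d{d\varphi}\big(\rho^2q-2\rho\big)~=~a\rho\,(\rho-R)\,,
\end{equation}
and also, for $d=\rho-R$,
$$d\,'~=~\frac{\rho}{2y}\,\big(p\,d+R\cos\varphi\big)\,.$$
The second equation shows that $d\not\equiv0$, and the first then shows that $d$ takes
both signs. With the integrating factor $E=\exp\big(-\int\rho p\,d\varphi/(2y)\big)$,
the derivative of $Ed$ has the sign of $y\cos\varphi$.

Suppose that $y>0$. Then $Ed$ increases on $[-\pi/2,\pi/2]$ and decreases on
$[\pi/2,3\pi/2]$. If $d(-\pi/2)=d(3\pi/2)$ were non-negative, $d$ would be non-negative
everywhere. Hence $\rho(-\pi/2)<R$. Since $y(-\pi/2)=\rho(-\pi/2)(b+1)-1$ is positive, it
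follows that $R(b+1)>1$.

If $y<0$, the same argument gives $\rho(-\pi/2)>R$, and hence $R(b+1)<1$. Then
$2/R>1/R>b+1$, so $Y_0<-1$.\qed
\medskip

{\bf Proof of Theorem \ref{t-one}.} Since $O\notin\D$, some non-constant affine function
vanishes at $O$ and is non-negative on the circle. It is a linear combination of $M$
and $B$. By Lemma~\ref{l-sign}, the measure $\nu$ of any closed orbit is nonzero and of
one sign. The second equation of (\ref{m-con}) then excludes contractible orbits.

For an outer orbit, (\ref{m-out}) shows that $\nu$ is positive. For an inner orbit we
have $Y_0<-1$, so we may take $\lambda=M+B=aR(\sin\varphi-Y_0)$. Then $n=1-y>0$, and
again $\nu$ is positive. Thus every closed orbit has $\Lambda>0$.

If there were two closed orbits, $y$ would have the same sign on both by
Lemma~\ref{l-dir}. Since $y$ is affine in $\rho$, it would keep this sign in the annulus
between them. The return map would then be an increasing diffeomorphism of a compact
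interval, fixing both ends, with derivative greater than $1$ at every fixed point. This
is impossible.\qed

\section{One Change of Sign.}\label{fold}

This section contains the central estimate.

\begin{theo}\label{t-two}
The system $(\ref{sys})$ has at most two essential closed orbits, counted with
multiplicity. If the count is two, then $O\in\D$, the orbits are outer, and the lowest
one attracts the nearby orbits below it. For given $a$ and $b$, a multiple essential
orbit occurs for at most one value of $R$.
\end{theo}

{\bf Outline of the Proof.} The main steps are as follows.
\begin{itemize}
\item The density of $\nu$ at height $\eta$ is negative exactly when $O$ lies in a
certain cap of the disk. These caps are nested, so for an outer orbit the density
changes sign at most once.
\item Suppose that an outer orbit has multiplier $1$. Then its cross-ratio with a
neighboring orbit is, to first order, always closer to $1$ on the way up than at the
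same height on the way down.
\item This fixes the sign of the second derivative of the return map. Hence the branch
of outer orbits obtained by varying $R$ can turn only once.
\end{itemize}

We include contractible orbits in the first step, for use in \S\ref{small}.

\begin{lem}\label{l-chord}
Suppose that $O\in\D$, and let $\Gamma$ be outer or contractible. Then
$d\nu=K(\eta)\,d\eta$, where the following hold for almost all $\eta$ in the range of $y$.
\begin{itemize}
\item[{\bf1.}] If $\Gamma$ is outer, there is a number $\eta_*$ such that $K(\eta)$ has the
sign of $\eta-\eta_*$.
\item[{\bf2.}] If $\Gamma$ is contractible, then either $K>0$, or there are numbers
$\eta_1<0<\eta_2$ such that $K(\eta)$ has the sign of $(\eta-\eta_1)(\eta-\eta_2)$.
\end{itemize}
\end{lem}

{\bf Proof.} By Lemma A.1, each $\eta$ interior to the range of $y$ is attained once on
the rising arc and once on the falling arc. Let $P_+$ and $P_-$ be the corresponding
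points $P(\varphi)$ of the unit circle. They depend continuously on $\eta$. Write
$M_\pm$, $B_\pm$ and $L_\pm=B_\pm+\eta M_\pm$ for the values at these points. For all but
finitely many $\eta$ we have $L_+>0>L_-$. Changing variables by (\ref{ydot}) gives
\begin{equation}\label{K}
K(\eta)~=~\frac{M_+}{L_+}-\frac{M_-}{L_-}~=~\frac{M_+B_--M_-B_+}{L_+L_-}
~=~aR\;\frac{\det(P_+-O,\;P_--O)}{|L_+L_-|}\,.
\end{equation}
Let $I(\eta)$ be the counterclockwise arc from $P_+$ to $P_-$, and let
$U(\eta)\subset\D$ be the open cap between this arc and its chord. This cap lies to the
right of the directed chord from $P_+$ to $P_-$. So $K(\eta)<0$ if $O\in U(\eta)$, and
$K(\eta)>0$ if $O\notin\overline{U(\eta)}$.

For $\eta\ge0$, the part of $\Gamma$ with $y\ge\eta$ runs from $P_+$ to $P_-$ with $\varphi$
increasing, through less than a full turn. Hence it projects onto $I(\eta)$. For
$\eta\le0$, the part with $y\le\eta$ runs from $P_-$ to $P_+$ with $\varphi$ decreasing,
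and again projects onto $I(\eta)$. Thus $I(\eta)$ shrinks strictly at both ends as
$\eta$ moves away from zero. Since $O\in\D$, it follows that
$$O\in\overline{U(\eta')}\quad\Longrightarrow\quad O\in U(\eta)
\qquad{\rm whenever}\quad0\le\eta<\eta'\quad{\rm or}\quad\eta'<\eta\le0\,.$$
For an outer orbit all heights are positive, and Statement 1 follows. For a contractible
orbit there are two cases. If $O\notin U(0)$, then $K>0$ almost everywhere. If
$O\in U(0)$, then by continuity $O\in U(\eta)$ for all small $|\eta|$, and we obtain the
second alternative of Statement 2.\qed

\begin{lem}\label{l-second}
If an outer orbit has multiplier $1$, then the return map $\rho(0)\mapsto\rho(2\pi)$ has
strictly positive second derivative there.
\end{lem}

{\bf Proof.} By Theorem~\ref{t-one} we have $O\in\D$. Since $\int K\,d\eta=\Lambda=0$,
Lemma~\ref{l-chord} shows that
\begin{equation}\label{partial}
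\int_{\min y}^{\eta}K~<~0\qquad{\rm for}\qquad\min y<\eta<\max y\,.
\end{equation}
At a fixed point of multiplier $1$, the sign of the second derivative is unchanged by an
increasing change of coordinate. We use $u=\log(\rho q)=\log(1+y)$. Differences of $u$
are, up to sign, the logarithms of the cross-ratios in (\ref{cross}). By (\ref{ydot}) and
(\ref{dphi}),
$$\frac{du}{d\varphi}~=~f(\varphi,u)~=~\frac{M+B/y}{2q}\,,\qquad y=e^u-1\,,$$
and therefore
$$f_u=-\frac{B\,(1+y)}{2q\,y^2}\,,\qquad f_{uu}=-\Big(1+\frac2y\Big)f_u\,.$$
Let $v(\varphi)=\partial u(\varphi)/\partial u(0)>0$. Along our orbit $v$ is periodic, and
$$d\log v~=~f_u\,d\varphi~=~-\frac By\,ds~=~M\,ds-\frac{dy}y\,.$$
Let $v_+(\eta)$ and $v_-(\eta)$ be the values of $v$ at height $\eta$ on the rising and
falling arcs. Integrating over the part of the orbit below height $\eta$, and using
(\ref{partial}), we obtain
$$\log v_+(\eta)-\log v_-(\eta)~=~\int_{\min y}^\eta K~<~0\,.$$
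By the second variational equation, the second derivative of the return map is
$$\int_0^{2\pi}f_{uu}\,v\,d\varphi~=~-\oint\Big(1+\frac2y\Big)dv
~=~-2\oint\frac{v\,dy}{y^2}
~=~2\int_{\min y}^{\max y}\frac{v_-(\eta)-v_+(\eta)}{\eta^2}\,d\eta\,,$$
which is positive.\qed
\medskip

{\bf Proof of Theorem \ref{t-two}.} If there is an inner orbit, then $O\notin\D$ by
Lemma~\ref{l-dir}, and Theorem~\ref{t-one} applies. So we need only count outer orbits,
with $b>1$. Fix $a$ and $b$, and write $\Pi(x,R)$ for the return map
$x=\rho(0)\mapsto\rho(2\pi)$ in the region $y>0$.

Lemma B.1 (in Appendix B) shows that $\partial_R\Pi<0$, and that the outer orbits for all
values of $R$ form the graph of one analytic function $R=\mathcal R(x)>0$, defined on an
open interval. Differentiating $\Pi(x,\mathcal R(x))=x$ gives
$$\partial_x\Pi-1~=~-\partial_R\Pi\cdot\mathcal R'\,.$$
Thus an orbit is attracting and hyperbolic where $\mathcal R'<0$, repelling and
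hyperbolic where $\mathcal R'>0$, and multiple where $\mathcal R'=0$. In the last case it
is exactly double by Lemma~\ref{l-second}, and a second differentiation gives
$$\mathcal R''~=~-\,\partial_x^2\Pi\,/\,\partial_R\Pi~>~0\,.$$
Every critical point of $\mathcal R$ is therefore a nondegenerate minimum, so there is at
most one. Hence $\mathcal R$ takes each value at most twice, counting multiplicity, and at
most one value of $R$ has a multiple orbit.

If there are two orbits, then $\mathcal R'<0$ at the lower one, which is attracting. If
there is a double orbit, then $\Pi(x,R)>x$ on both sides of it, so it attracts from
below. In either case $O\in\D$ by Theorem~\ref{t-one}.\qed

\begin{ex}\label{ex-two}
Two outer orbits do occur. (Compare \cite{N}.) Take $b=3/2$. For $h>h_0=-1/(b+1)$, the
function $H=\rho^2q-2\rho$ equals $h$ on the graph
$$\rho_h=(1+y_h)/q\,,\qquad y_h=\sqrt{1+hq}\,.$$
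By (\ref{ham}), for fixed $h$ and $R$ and small $a$, the orbit starting at $\rho_h(0)$
returns with $H$ changed by
$$a\,\big(m(h)-R\big)\int_0^{2\pi}\rho_h\,d\varphi~+~O(a^2)\,,\qquad{\rm where}\qquad
m(h)=\frac{\int\rho_h^2\,d\varphi}{\int\rho_h\,d\varphi}\,.$$
The number $m(h)$ is at least the mean value of $\rho_h$. Hence $m(h)\to\infty$ as
$h\to\infty$. Also $m(h)$ exceeds the mean value of $1/q$, which is $2/\sqrt5$.

Since $\partial_h\rho_h=1/(2y_h)$, the derivative $m'$ has the sign of
$\int(2\rho_h-m)\,d\varphi/y_h$. As $h\downarrow h_0$, the measure $d\varphi/y_h$ has
unbounded mass which concentrates at $\varphi=-\pi/2$. There $2\rho_h$ tends to
$4/5<2/\sqrt5$. So $m'<0$ near $h_0$, and we can choose $h_1<h_2<h_3$ and $R$ with
$m(h_2)<R<\min\big(m(h_1),m(h_3)\big)$. For small $a$ the displacement then changes sign
twice, which gives two outer orbits. Between them $\mathcal R$ has a critical point, which
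gives a double orbit for another value of $R$.
\end{ex}

\section{Two Changes of Sign.}\label{small}

We now turn to contractible orbits. By Theorem~\ref{t-one} we may assume that $O\in\D$.
Then
$$MB'-BM'~=~-aR\,\big(1-O\cdot P(\varphi)\big)~<~0\,.$$
The line $B=0$ passes through $O$, so $B$ has two simple zeros $\varphi_N$ and $\varphi_S$
on the circle. By the last inequality they can be labeled so that
\begin{equation}\label{NS}
B'<0<M\quad{\rm at}~~\varphi_N\,,\qquad\qquad M<0<B'\quad{\rm at}~~\varphi_S\,.
\end{equation}
Each zero gives an equilibrium, $N$ or $S$, provided that $q>0$ there. In the coordinates
$(\varphi,y)$, the linearization at an equilibrium has determinant $-\rho B'/2$ and trace
$\rho M/2$. Thus {\it $N$ is a source, and $S$ is a saddle with negative trace.}

\begin{theo}\label{t-small}
There is at most one contractible closed orbit. If there is one, then it is hyperbolic
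and attracting, the only equilibrium inside it is $N$, and $b>1$.
\end{theo}

The uniqueness is due to Zegeling \cite{Z}. The folded Schwarzian gives a short proof,
together with the further information that we need.
\medskip

{\bf Proof.} Let $\Gamma$ be contractible. The second equation of (\ref{m-con}) excludes
$K>0$, so the other alternative of Lemma~\ref{l-chord} holds. Using both equations of
(\ref{m-con}),
$$0~<~\int\frac{(\eta-\eta_1)(\eta-\eta_2)}{1+\eta}\,d\nu
~=~\eta_1\eta_2\int\frac{d\nu}{1+\eta}~=~\eta_1\eta_2\,\Lambda\,.$$
Since $\eta_1\eta_2<0$, we have $\Lambda<0$. So $\Gamma$ is hyperbolic and attracting.

The equilibria inside $\Gamma$ have total index $1$, so $\Gamma$ encloses $N$ and not $S$.
Two such orbits would bound an annulus without equilibria. By the
Poincar\'e--Bendixson Theorem, a point of this annulus close to its boundary would tend in
backward time to a contractible closed orbit. This is impossible, since all such orbits
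attract.

It remains to exclude $b\le1$. In that case $q(\pi/2)\le0$ and $B(\pi/2)>0$. We represent
angles in $(\pi/2,\,5\pi/2)$, which then contains $[\varphi_-,\varphi_+]$. Here
$\varphi_N<\varphi_S$, and $B$ is negative exactly between these two zeros. By Lemma A.1,
the points with $y=0$ and $\varphi_-<\varphi<\varphi_+$ lie inside $\Gamma$. Hence
$$\pi/2<\varphi_-<\varphi_N<\varphi_+<\varphi_S\,.$$
By (\ref{NS}) we have $\cos\varphi_N<a<\cos\varphi_S$. Since $q=p/(aR)$ at the zeros of
$B$, it follows that $q(\varphi_N)<q(\varphi_S)$. Now $q$ first increases and then
decreases on $(\pi/2,\,5\pi/2)$. Therefore $q(\varphi)-q(\varphi_N)$ has the sign of
$\varphi-\varphi_N$ on $[\varphi_-,\varphi_+]$. The same is then true of
$$F(\varphi)~=~\int_{\varphi_N}^\varphi\frac{M}{2q}
~=~\frac a2\int_{\varphi_N}^\varphi\frac1q~+~\frac12\log\frac{q(\varphi)}{q(\varphi_N)}\,,$$
while $B$ has the opposite sign. Put $V=(1+y)e^{-F}$. By (\ref{ydot}) we have
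$\dot V/V=B/(2q)$. So the Li\'enard-type energy
$$W~=~V-\log V-\int_{\varphi_N}^\varphi\frac B{2q}\qquad{\rm satisfies}\qquad
\dot W~=~(1+y)\,\big(e^{-F}-1\big)\,\frac B{2q}\,.$$
This is positive on $\Gamma$ except where $\varphi=\varphi_N$, which contradicts
periodicity.\qed

\section{Coexisting Cycles.}\label{co}

\begin{theo}\label{t-co}
If there is a contractible closed orbit, then there is exactly one essential closed
orbit. It is outer, hyperbolic and repelling.
\end{theo}

{\bf Proof.} We know that $O\in\D$ and $b>1$. Both $N$ and $S$ exist, and by
Lemma~\ref{l-dir} there is no inner orbit.

Both ends of the cylinder attract. For $\rho=0$ this holds because $\re\varepsilon<0$.
Near $\rho=\infty$ the angle $\varphi$ increases with time, and $w=1/\rho$ satisfies
$$\frac{dw}{d\varphi}~=~-\frac{w\,(p-aRw)}{2(q-w)}\,.$$
The solution $w=0$ has exponent $-\frac a2\int_0^{2\pi}d\varphi/q<0$. It follows that every
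backward orbit stays in a compact part of $\cC$.

Let $\Delta$ be the closed disk bounded by the contractible orbit. Let $\Gamma_1$ be the
lowest outer orbit, if there is one. Since $y>0$ above $\Gamma_1$, the disk $\Delta$ lies
below it. Let $\Omega$ be the set of points outside $\Delta$ and below $\Gamma_1$; if there is
no outer orbit, let $\Omega=\cC\smallsetminus\Delta$. This open set is invariant. Its
closure contains no equilibrium except $S$, and no closed orbits except $\partial\Delta$
and $\Gamma_1$.

Choose a point of $\Omega$ which is not on the unstable manifold of $S$. By the
Poincar\'e--Bendixson Theorem, its backward limit set is either a closed orbit, or a union
of homoclinic loops at $S$ towards which its orbit spirals. The second possibility cannot
occur. Indeed $S$ has negative trace, so the derivative of the passage map near $S$ tends
to zero at the separatrix, and such a union attracts the orbits that follow it. The limit
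set is not $\partial\Delta$, which also attracts.

Hence $\Gamma_1$ exists, and repels the nearby orbits below it. By Theorem~\ref{t-two} the
number of essential orbits, counted with multiplicity, cannot be two. So $\Gamma_1$ is the
only one, and it is hyperbolic.\qed

\begin{ex}\label{ex-five}
Contractible orbits do occur. (Compare \cite{W}.) Fix $0<a<1$ and
$b>(1+a^2)/\sqrt{1-a^2}$, and choose $R$ so that $Y_0=\sqrt{1-a^2}$. Then
$O=P(\varphi_0)$ lies on the unit circle, and $M=B=0$ at $\varphi_0$. The corresponding
equilibrium has trace zero. Its determinant is positive, since
$$B'(\varphi_0)~=~a^2R-Y_0~=~\frac{1+a^2-bY_0}{b-Y_0}~<~0\,.$$
When $R$ varies, this zero of $B$ moves with velocity $aq/B'\ne0$, and
$M'(\varphi_0)=Y_0\ne0$. So the trace crosses zero transversally. Hopf's Theorem gives
small closed orbits around the equilibrium for suitable nearby values of $R$.
\end{ex}

{\bf Proof of the Main Theorem.} By \S\ref{pre} we may assume Hypothesis~\ref{H}. If there
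is a contractible closed orbit, Theorems~\ref{t-small} and \ref{t-co} give one such orbit
and one outer orbit, hyperbolic and of opposite stability. They lift to five cycles in the
plane. If there is no contractible orbit, Theorem~\ref{t-two} gives no closed orbit, one
hyperbolic essential orbit, or outer orbits of total multiplicity two.

In the first and last of these situations we have $O\in\D$ and $b>1$, so that $0<a<1<b$.
The equilibria $N$ and $S$ then exist and lie below every outer orbit. Hence the lift of
an outer orbit surrounds eight nonzero equilibria together with the origin. This gives the
list {\bf(a)}--{\bf(d)}.

A non-hyperbolic limit cycle is outer. Undoing the normalization, it can occur only in the
half-plane $\im\varepsilon\cdot\im A<0$, and there only on one ray, by the last statement of
Theorem~\ref{t-two}.

Finally, case {\bf(a)} occurs when (\ref{bend}) fails. Case {\bf(b)} occurs for small $R$,
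after the Hopf bifurcation at the origin, since then $O\notin\D$. Cases {\bf(c)} and
{\bf(d)} occur by Examples~\ref{ex-two} and \ref{ex-five}.\qed

\section*{Appendix A: The Shape of a Closed Orbit.}

{\bf Proof of Lemma A.1.} If $\varphi$ were constant on $\Gamma$, then $y=0$ and $\rho=1/q$
would be constant too, which is impossible. For each $\eta$, the function $B+\eta M$ is a
trigonometric polynomial of degree one in which $\sin\varphi$ has coefficient $aR\ne0$. So
it has at most two zeros on the circle. By (\ref{ydot}), a constant height would therefore
force a constant angle. Thus both $\varphi$ and $y$ are non-constant analytic functions of
time.

If $y=0$ at a point of $\Gamma$, then $B\ne0$ there, since the point is not an equilibrium.
So the zeros of $y$ are simple, and each is a strict local extremum of $\varphi$.

The curve $\Gamma$ separates the cylinder. Hence, along any curve transverse to $\Gamma$,
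successive intersections with $\Gamma$ have opposite orientations. Apply this to a
transverse fiber $\{\varphi\}\times(0,\infty)$. The orientation of an intersection is the
sign of $y=\rho q-1$, which changes at most once along the fiber. So all but finitely many
fibers meet $\Gamma$ at most twice.

If $\Gamma$ is essential, the number of these intersections is odd, and hence equal to one.
Then $\varphi$ has no local extremum, which proves Statement 1.

If $\Gamma$ is contractible, then $\varphi$ lifts to a periodic real function which takes
almost every value modulo $2\pi$ at most twice. So it has just one local minimum
$\varphi_-$ and one local maximum $\varphi_+$, and $\varphi_+-\varphi_-\le2\pi$. If equality
held, both extrema would occur at the same point $(\varphi,1/q(\varphi))$ of the simple
curve $\Gamma$, which is impossible. Above every angle in $[\varphi_-,\varphi_+]$ there is a
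point of $\Gamma$ with $y\ge0$, so $q>0$ there. This proves Statement 2.

Now suppose that $q>0$ on $\Gamma$, and let $\eta$ be a regular value of $y$ on $\Gamma$. The
curve $\rho=(1+\eta)/q(\varphi)$ is a circle or a single arc, parametrized by $\varphi$. It
meets $\Gamma$ an even number of times, with orientations given by the sign of $B+\eta M$.
Four intersections would give this function at least three zeros. So $y$ takes each regular
value at most twice, and Statement 3 follows.\qed

\section*{Appendix B: The Branch of Outer Orbits.}

Fix $a>0$ and $b>1$, and let $R$ range over all real numbers. In the region $\rho q>1$ the
orbits satisfy
$$\frac{d\rho}{d\varphi}~=~\frac{\rho\,(\rho p-aR)}{2(\rho q-1)}\,.$$
The right side has strictly negative derivative with respect to $R$, so this is a rotated
family in the sense of Duff \cite{D}. Let $T$ be the set of $x$ such that, for some $R$, the
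solution with $\rho(0)=x$ is $2\pi$-periodic.

\begin{lemB}
We have $\partial_R\Pi<0$ wherever the return map $\Pi$ is defined. The set $T$ is empty or
is an open interval $(x_0,\infty)$. For $x\in T$ the parameter $R=\mathcal R(x)$ is unique
and positive, and depends analytically on $x$.
\end{lemB}

{\bf Proof.} The inequality follows from the variational equation, and uniqueness from the
comparison theorem for scalar equations. By the Implicit Function Theorem, $T$ is open and
$\mathcal R$ is analytic. Positivity follows from (\ref{bend}).

It remains to show that $x_1\in T$ and $x>x_1$ imply $x\in T$. Let $\rho_1$ be the periodic
solution through $x_1$, with parameter $R_1$. Above $\rho_1$ the right side of the equation
grows at most linearly in $\rho$, so no solution escapes to infinity. For $R\le R_1$, the
forward solution from $(0,x)$ stays above $\rho_1$, and hence is defined on $[0,2\pi]$. For
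$R\ge R_1$, the same is true of the backward solution from $(2\pi,x)$.

If $\Pi(x,R_1)=x$, we are done. Suppose that $\Pi(x,R_1)<x$. Decrease $R$ until $xp-aR>0$
for all $\varphi$. The forward solution can then cross the level $\rho=x$ only upward, so
$\Pi(x,R)>x$. For some intermediate $R$ the solution is periodic.

Suppose instead that $\Pi(x,R_1)>x$. Then for $R=R_1$ the backward solution from $(2\pi,x)$
has $\rho(0)<x$. Increase $R$ until $xp-aR<0$ for all $\varphi$. The backward solution then
has $\rho(0)>x$, and again some intermediate $R$ gives a periodic solution.\qed

\end{document}
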